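# The exact boundary regularity at which symplectic packing stability fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cristofaro-Gardiner and Hind found open subsets of $\mathbb R^4$ that cannot be fully packed by equal balls. We determine exactly how regular such a counterexample can be. For every modulus of continuity $\sigma$ weaker than Lipschitz there is a star-shaped counterexample with $C^{1,\sigma}$ boundary. In contrast, every compact connected symplectic 4-manifold with $C^{1,1}$ boundary has packing stability. In particular there is no $C^2$ counterexample, which answers a question of Edtmair.

## 1. Introduction

Let $X$ be a symplectic 4-manifold of finite volume. The packing number $p_k(X)$ is the supremum of the volume fractions covered by $k$ disjoint equal symplectic balls. We call $X$ *stable* if $p_k(X)=1$ for all large $k$.

Write $U\preceq V$ if every compact subset of $U$ has a neighbourhood that embeds symplectically in $V$. Say that $U$ *fills* $V$ if, in addition, the volumes agree. Both relations are transitive. Let $c_k$ be the ECH capacities [H1], and put $e_k(X)=c_k(X)-2\sqrt{k\operatorname{vol}X}$.

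A *domain* is a connected, relatively compact open subset of a smooth symplectic 4-manifold. A *modulus* is a continuous, concave, increasing function $\sigma$ with $\sigma(0)=0$. A domain is of class $C^{1,\sigma}$ if it has the form $\{\rho<0\}$, where $0$ is a regular value of $\rho$ and $d\rho$ has modulus of continuity $O(\sigma)$. The case $\sigma(r)=r$ is $C^{1,1}$.

### Previous results

Closed connected 4-manifolds are stable [Bi, BHO]. The first counterexamples to stability are due to Cristofaro-Gardiner and Hind.

**(K1)** [CH, Theorem 1.1, Proposition 4.1]. *Let $g:[0,\infty)\to(0,\infty)$ be convex and integrable, and let $X_g=\{\pi|w|^2<g(\pi|z|^2)\}$. Then $e_k(X_g)\to-\infty$, and $p_k(X_g)<1$ for all $k$.*

These sets are symplectomorphic to bounded sets with very irregular boundary. The strongest later results that I know are Edtmair's.

**(K2)** [E1, Theorem A]. *Every domain with $C^\infty$ boundary is stable.*

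Edtmair also constructed an unstable star-shaped domain that is $C^1$-close to a ball, smooth away from one point, and of class $C^{1,\alpha}$ for all $\alpha<1$ [E1, Theorem C]. He notes that it is unknown whether counterexamples of class $C^2$ or higher exist, and that he does not expect his techniques to reach $C^2$ [E1, §1.3].

### New results

**Theorem A.** *Let $\sigma$ be any modulus with $\sigma(r)/r\to\infty$ as $r\to0$. Arbitrarily $C^1$-close to a ball there is a star-shaped domain $X\subset\mathbb R^4$ of class $C^{1,\sigma}$, smooth away from one boundary point, that is not filled by any finite disjoint union of balls. In particular $p_k(X)<1$ for all $k$.*

**Theorem B.** *Every domain of class $C^{1,1}$ is stable.*

Since $\sigma(r)/r$ is monotone, the two theorems cover every modulus: **all $C^{1,\sigma}$ domains are stable if and only if $\sigma(r)=O(r)$.**

**Corollary.** *(a) No $X_g$ is filled by a finite disjoint union of $C^{1,1}$ domains, and the same holds for the domains of Theorem A. (b) Every $C^{1,1}$ domain $X\subset\mathbb R^4$ has $e_k(X)=O(1)$.*

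Part (b) was known for smooth boundary [E1, Theorem D].

The main new ingredient concerns the plane. Let $D(a)$ be the open disc of area $a$ centred at $0$, and $\mathcal G(D(a))$ its group of compactly supported area-preserving diffeomorphisms. Put $|\phi|=\|D\phi-I\|_\infty$.

Call $\phi$ an *approximate product of $N$ commutators in $D(a)$* if for every $\eta>0$ we can write $\phi=c\,\varphi^1_E$. Here $c$ is a product of $N$ commutators in $\mathcal G(D(a))$, and $\varphi_E^1$ is the time-one map of a Hamiltonian $E$ compactly supported in $D(a)$ with $\|E\|_\infty<\eta$.

**Theorem C.** *There are absolute constants $\epsilon_0>0$ and $N_1$ such that every $\phi\in\mathcal G(D(a))$ with zero Calabi invariant and $|\phi|\le\epsilon_0$ is an approximate product of $N_1$ commutators in $D(2a)$.*

Bounds on commutator length in a $C^\infty$ neighbourhood of the identity are known [E2]. Theorem C needs only a $C^1$ neighbourhood.

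We use (K1) and (K2) as inputs. The idea of converting a factorization into half-turns into a decomposition of a 4-manifold is Edtmair's, as is Lemma 4.2. The rescaling scheme in §3 is inspired by Mather [M]. Lemma 2.2 is a variant of the displacement tricks of Sikorav and of [BIP]. We make no claim in dimensions above four.

## 2. Preliminaries

The letter $C$ denotes absolute constants unless stated otherwise. Matrices carry the Hilbert–Schmidt norm. $B_r\subset\mathbb R^2$ is the open disc of radius $r$. Radial functions of $z$ are written as functions of $x=\pi|z|^2$.

We use the convention $\iota_{X_H}\omega=dH$. The Hamiltonian $H\#K=H_t+K_t\circ(\varphi_H^t)^{-1}$ generates $\varphi_H^t\varphi_K^t$. The Calabi homomorphism is $\operatorname{Cal}(\varphi^1_H)=\iint H$.

**Generating functions.** For $S$ on $\mathbb R^{2n}$ with $\|D^2S\|_\infty$ small, define a symplectomorphism $\langle S\rangle$ by
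$$\langle S\rangle\big(p-\tfrac12X_S(p)\big)=p+\tfrac12X_S(p).$$
We use the following standard facts.

- Every symplectomorphism with $|\phi|$ small has this form.
- The derivative of $\langle S\rangle$ is $(I+\frac12DX_S(p))(I-\frac12DX_S(p))^{-1}$. Hence $|\langle S\rangle|\asymp\|D^2S\|_\infty$ and $|\langle S\rangle|_2\asymp\|D^2S\|_2$, where $|\phi|_2=\|D\phi-I\|_{L^2}$.
- A path $\langle S_t\rangle$ is generated by $\partial_tS_t\circ(\mathrm{id}+\frac12X_{S_t})^{-1}$.

For compactly supported $\phi$ on $\mathbb R^2$ we take $S$ compactly supported. Let $a_\phi$ be the compactly supported primitive of $\phi^*\lambda-\lambda$, where $\lambda=\frac12\omega(z,dz)$. Then $a_{\phi\psi}=a_\phi\circ\psi+a_\psi$, and $a_{\langle S\rangle}=S$ at fixed points.

For a bounded open set $\Omega$, let $\mathcal G(\Omega)$ be the group of those $\phi$ with $\phi=\mathrm{id}$ and $a_\phi=0$ outside a compact subset of $\Omega$. For discs this agrees with the earlier definition. We have $\langle S\rangle\in\mathcal G(\Omega)$ exactly when $S\in C_c^\infty(\Omega)$, and
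$$\langle T\rangle^{-1}\langle S\rangle\in\mathcal G(\Omega)\quad\text{if}\quad(\mathrm{id}-\tfrac12X_S)(\operatorname{supp}(S-T))\subset\Omega.\tag{2.1}$$

A *layer* in $\Omega$ is an area-preserving diffeomorphism supported in the interiors of finitely many disjoint closed round discs in $\Omega$. Its restrictions to these discs are its *cells*.

**Lemma 2.1.** *There is an absolute $m_0$ such that every $\phi\in\mathcal G(\Omega)$ with $|\phi|$ small is a product of $m_0$ layers $L_i$ in $\Omega$ with $|L_i|\le C|\phi|$.*

*Proof.* Write $\phi=\langle S\rangle$ and $d=\operatorname{dist}(\cdot,\Omega^c)$. Then $|D^lS|\le C|\phi|d^{2-l}$ for $l\le2$.

Take a Whitney cover of $\Omega$ by discs of radius comparable to $d$. Colour it with $m_0$ colours so that tripled discs of one colour are disjoint and lie in $\Omega$. Take a partition of unity supported in the doubled discs, with $l$-th derivatives $O(d^{-l})$. Let $\zeta_i$ be the sum of its members of colour at most $i$.

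Then $\|D^2(\zeta_iS)\|_\infty\le C|\phi|$. Put $L_i=\langle\zeta_{i-1}S\rangle^{-1}\langle\zeta_iS\rangle$ and apply (2.1). ∎

For a disc $U$, write $\phi\sim_n\psi$ *in $U$* if $\phi\psi^{-1}$ is a product of $n$ commutators in $\mathcal G(U)$. Replacing one factor of a product by a conjugate costs one commutator.

Any two symplectic embeddings of a finite disjoint union of closed discs into $U$ differ by an element of $\mathcal G(U)$. So any two embedded copies of a layer are conjugate. Also, finitely many round discs with total area at most $|U|/C$ can be translated to be disjoint in $U$, as one sees by enclosing them in dyadic squares.

**Lemma 2.2.** *Let $U'\subset U$ be a closed concentric disc. Let $U'\supset\Omega_1\supset\dots\supset\Omega_n$ be open sets with $\sum|\Omega_k|<|U\setminus U'|$. Suppose that $\chi_k$ and $\tau_k=\chi_k\cdots\chi_n$ are each products of $m$ layers in $\Omega_k$. Let $\psi$ be a product of pairwise disjoint copies in $U$ of all the cells of all the $\chi_k$. Then $\tau_1\sim_{2m}\psi$ in $U$.*

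*Proof.* After shrinking the $\Omega_k$ slightly, there are symplectic embeddings $\iota_k:\Omega_k\to U\setminus U'$ with disjoint images. Indeed, extend the area form from $\Omega_k$ to a large disc while adding very little area, and apply Moser's theorem.

Let $\iota_0$ be the inclusion of $\Omega_1$, and put $P=\prod_{k=1}^{n-1}(\iota_k)_*\tau_{k+1}$. Conjugating one layer at a time, for all $k$ at once, gives
$$\tau_1P=\prod_{k=1}^n(\iota_{k-1})_*\tau_k\ \sim_m\ \prod_{k=1}^n(\iota_k)_*\tau_k=\Big(\prod_{k=1}^n(\iota_k)_*\chi_k\Big)P\ \sim_m\ \psi P.\qquad∎$$

## 3. Proof of Theorem C

We show that, at the cost of boundedly many commutators, the support of $\phi$ can be shrunk while the bound on $|\phi|$ is kept. The gain comes from splitting $\phi$ into many small factors and translating them at random.

We use two standard facts from analysis.

- **Divergence equation** [Bo]. On a disc, every $f\in L^2$ of mean zero equals $\operatorname{div}w$ for some $w\in W_0^{1,2}$ with $\|Dw\|_2\le C\|f\|_2$.
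- **Lipschitz truncation** [L, BH]. For $F\in W^{2,2}(\mathbb R^2)$ and $\lambda>0$ there is $\tilde F$ with $\|D^2\tilde F\|_\infty\le C\lambda$ and $\tilde F=F$ almost everywhere on $\{\mathcal M|D^2F|\le\lambda\}$. Here $\mathcal M$ is the Hardy–Littlewood maximal operator.

Fix an even $\kappa\in C_c^\infty(B_{1/4})$ with $\kappa\ge0$ and $\int\kappa=1$. Put $\kappa_j(z)=4^j\kappa(2^jz)$.

**Lemma 3.1.** *Let $\phi=\mathrm{id}+u\in\mathcal G(B_1)$ with $|\phi|\le\epsilon$, where $\epsilon$ is small. For every $n$ there are $g_0=\mathrm{id},g_1,\dots,g_n\in\mathcal G(B_2)$ with*
$$|g_ig_{i-1}^{-1}|\le C\epsilon/n,\qquad\|Dg_i-I-\tfrac inDu\|_2\le C\epsilon^2.$$

*Proof.* We claim that for an absolute $C_0$, and every $g\in\mathcal G(B_2)$ with $|g|\le2C_0\epsilon$, there is $F\in C_c^\infty(B_2)$ with
$$\|D^2F\|_\infty\le C_0\epsilon,\qquad\|DX_F\circ g-Du\|_2\le C\epsilon^2,\qquad\|D^3F\|_\infty\le C_u.$$
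Here $C_u$ may depend on $u$ and $\epsilon$, but not on $g$.

Put $w=u\circ g^{-1}$ and $P=Du\circ g^{-1}$, so that $Dw=P+O(\epsilon^2)$. Area preservation gives $\operatorname{tr}Du=-\det Du$, hence $\operatorname{div}w=O(\epsilon^2)$. Correcting $w$ by a solution of the divergence equation on $B_{3/2}$, we obtain $F_1\in W_0^{2,2}(B_{3/2})$ with $\|DX_{F_1}-P\|_2\le C\epsilon^2$.

Since $|P|\le\epsilon$, the set $\{\mathcal M|D^2F_1|>2\epsilon\}$ has area $O(\epsilon^2)$ and lies in $B_{7/4}$. Truncation therefore gives $F_2$, supported in $\overline{B_{7/4}}$, with $\|D^2F_2\|_\infty\le C_0\epsilon$ and $\|DX_{F_2}-P\|_2\le C\epsilon^2$. The constant $C_0$ comes from the truncation theorem alone.

Finally, $P$ is $2\|D^2u\|_\infty$-Lipschitz. So mollifying $F_2$ at a small scale independent of $g$ proves the claim.

Let $h=1/(nq)$ with $q$ a large integer. Starting from $g=\mathrm{id}$, replace $g$ by $\varphi_F^h\circ g$, where $F$ is given by the claim. Do this $nq$ times. Throughout, $|g|\le e^{C_0\epsilon}-1\le2C_0\epsilon$. Each step changes $Dg$ by $h\,Du$, up to an $L^2$ error of at most $Ch\epsilon^2+C_u'h^2$. Take $q$ so large that $C_u'h\le\epsilon^2$, and let $g_i$ be the result after $iq$ steps. ∎

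The next lemma turns smallness in $L^2$ into uniform smallness. It is essential that $C_*$ does not depend on $K$.

**Lemma 3.2.** *There is an absolute $C_*$ with the following property. For every integer $K\ge1$ there is $\beta>0$ such that if*
$$0<\delta\le\beta,\quad S\in C_c^\infty(B_3),\quad\|D^2S\|_\infty\le K\delta,\quad\|D^2S\|_2\le\beta\delta,$$
*then $\langle S\rangle\sim_{2m_0}\psi$ in $B_5$ for some $\psi\in\mathcal G(B_4)$ with $|\psi|\le C_*\delta$.*

*Proof.* Constants $C_K$ may depend on $K$, and $\beta$ is small in terms of them.

*Step 1: a decomposition with small increments.* For $j\ge0$ put
$$S_j=\frac1K\sum_{l=0}^{K-1}S*\kappa_{j+l},\qquad A_j=D^2S_j.$$
The differences $\Delta_j=S_j-S_{j-1}=\frac1K(S*\kappa_{j-1+K}-S*\kappa_{j-1})$ satisfy
$$|D^l\Delta_j|\le C\delta\,2^{-(2-l)j}\qquad(l=0,1,2).\tag{3.1}$$
Also $\operatorname{Lip}(A_j)\le C_K\delta2^j$ and $\|A_0\|_\infty\le C_K\beta\delta\le\delta$.

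Choose $J$ with $\|A_J-D^2S\|_\infty\le\delta$, and redefine $S_{J+1}=S$. Estimate (3.1) remains true for $j=J+1$: for $l=0,1$, sum the original estimates over $j>J$.

*Step 2: counting oscillations.* Let $f=D^2S$. Write $f_Q$ for its mean on a square $Q$, and $\mathbb E_jf$ for its conditional expectation on dyadic squares of side $2^{-j}$. Going through the levels $j=0,\dots,J$, *mark* a dyadic square $Q$ of level $j$ if either of the following holds.

1. $|f_Q-f_{\hat Q}|>\delta$. Here $\hat Q$ is the smallest strict ancestor of $Q$ satisfying this same condition, and $f_{\hat Q}=0$ if there is none.
2. $\sup_Q|A_j-f_Q|>\delta$.

By orthogonality of martingale increments, the areas of the squares of type 1 sum to at most $\delta^{-2}\|f\|_2^2$.

For type 2 we use the square function estimate (cf. [JSW])
$$\sum_{j=0}^J\|A_j-\mathbb E_jf\|_2^2\le C_K\|f\|_2^2.$$
It follows from Young's inequality, because the Haar block $d_l=\mathbb E_lf-\mathbb E_{l-1}f$ contributes at most $C_K2^{-|j-l|/2}\|d_l\|_2$ to the $j$-th norm. By the Lipschitz bound, $|A_j-f_Q|>\delta/2$ on a fraction $1/C_K$ of each square of type 2. Thus
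$$\sum_{Q\text{ marked}}|Q|\le C_K\beta^2.$$
In particular no square of level $0$ is marked.

Let $b(z)=4(1+|z|^2)^{-2}$, let $z_Q$ be the centre of $Q$, and put
$$a_j(z)=\sum_{Q\text{ marked of level }j}b\big(2^j(z-z_Q)\big),\qquad s_j=\sum_{l\le j}a_l.$$
Then $a_0=a_{J+1}=0$ and $0\le a_j\le C$. Moreover $|D^la_j|\le C2^{lj}a_j$ for $l\le2$, and $\int s_J\le C_K\beta^2$.

Along a run of levels at which the square containing $z$ is unmarked, $A_j(z)$ stays within $2\delta$ of a fixed matrix. Each marked level adds at least $1$ to $s_j(z)$. Together with (3.1), this gives
$$|A_j(z)-A_i(z)|\le C\delta\big(1+|s_j(z)-s_i(z)|\big)\qquad(0\le i,j\le J+1).\tag{3.2}$$

*Step 3: stopped sums.* Let $\theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For integers $k\ge0$ put
$$T_k=S_0+\sum_{j=1}^{J+1}\theta(s_j-k)\Delta_j.$$
Then $T_n=S$ for some $n$. The function $S-T_k$ is supported in $E_k=\{s_J\ge k+1\}\cap\overline{B_{7/2}}$, and $\sum_k|E_k|\le\int s_J\le C_K\beta^2$.

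Put $\bar a_j=\sum_{l\le j}2^{l-j}a_l\le C$, so that $|D^ls_j|\le C2^{lj}\bar a_j$ for $l=1,2$. Fix $z$. By (3.1), the terms of $D^2T_k(z)$ in which a derivative falls on $\theta$ total at most $C\delta\sum_{j\in W}\bar a_j(z)$, where $W=\{j:k+1\le s_j(z)\le k+2\}$. If nonempty, $W$ is an interval $[j_1,j_2]$, and
$$\sum_{j\in W}\bar a_j\le C+2(s_{j_2}-s_{j_1})\le C.$$

Summation by parts now gives
$$D^2T_k=\sum_{j=0}^{J+1}(\theta_j-\theta_{j+1})A_j+O(\delta),$$
where $\theta_j=\theta(s_j-k)$ for $j\le J+1$ and $\theta_{J+2}=0$. The sum is a convex combination, so $\|D^2T_k\|_\infty\le CK\delta$. An index $j$ with nonzero weight satisfies $s_j<k+2$, and either $s_j\ge k-C$ or $j=J+1$. By (3.2),
$$|s_i(z)-k|\le C\quad\Longrightarrow\quad|D^2T_k(z)-A_i(z)|\le C'\delta,\tag{3.3}$$
with $C'$ absolute. Taking $i=k=0$ gives $|\langle T_0\rangle|\le C\delta$.

*Step 4: the factors $\chi_k=\langle T_{k-1}\rangle^{-1}\langle T_k\rangle$ satisfy $|\chi_k|\le C\delta$.* By the derivative formula, it suffices to prove $|D^2T_k(p)-D^2T_{k-1}(p')|\le C\delta$ whenever
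$$p+\tfrac12X_{T_k}(p)=p'+\tfrac12X_{T_{k-1}}(p').$$
This equation implies $|p-p'|\le|\nabla(T_k-T_{k-1})(p)|$.

If $s_J(p)<k$, then $T_k=T_{k-1}$ near $p$ and there is nothing to prove. Otherwise let $i$ be the first index with $s_i(p)\ge k$, so that $s_i(p)\le k+C$. Only terms with $j\ge i$ contribute to $T_k-T_{k-1}$ near $p$. Hence $|p-p'|\le C\delta2^{-i}$, and
$$|s_i(p)-s_i(p')|\le1,\qquad|A_i(p)-A_i(p')|\le C_K\delta^2\le\delta.$$
Applying (3.3) at $p$ and at $p'$ gives the required bound.

*Step 5: conclusion.* We have $\tau_k=\chi_k\cdots\chi_n=\langle T_{k-1}\rangle^{-1}\langle S\rangle$, and $|\tau_k|\le CK\delta$ is small. Choose small nested neighbourhoods $\Omega_k\subset B_4$ of the sets $(\mathrm{id}-\frac12X_S)(E_{k-1})$, with $\sum|\Omega_k|\le C_K\beta^2$. By (2.1), both $\tau_k$ and $\chi_k=\tau_k\tau_{k+1}^{-1}$ lie in $\mathcal G(\Omega_k)$.

Apply Lemma 2.1 to them. The cells of the $\chi_k$ have norm at most $C\delta$ and total area at most $m_0\sum|\Omega_k|$. Translate them to be disjoint in $B_1$, and call their product $\psi'$. By Lemma 2.2, $\psi=\langle T_0\rangle\psi'$ has the required properties. ∎

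**Proposition 3.3.** *There are absolute $\epsilon_0,N_0$ such that every $\phi\in\mathcal G(B_{100})$ with $\operatorname{Cal}\phi=0$ and $|\phi|\le\epsilon_0$ satisfies $\phi\sim_{N_0}\psi$ in $B_{101}$, for some $\psi\in\mathcal G(B_4)$ with $|\psi|\le\epsilon_0$.*

*Proof.* Let $n$ be a large integer, fixed at the end. Let $\epsilon\le n^{-2}$ be small in terms of $n$, and suppose $|\phi|\le\epsilon$. Constants $C$ do not depend on $n$.

*Shrinking the support.* Apply the formula in the proof of Lemma 2.1 with a fixed finite partition of unity. This writes $\phi$ as a product of at most $C$ maps of norm at most $C\epsilon$, each supported in a disc of radius less than $1/2$. Translating them gives $\phi\sim_C\phi_1=\langle S\rangle\in\mathcal G(B_{1/2})$, with $|\phi_1|\le C\epsilon$.

*Removing low frequencies.* Let $\mathcal K$ be the group of area-preserving diffeomorphisms supported in $\overline{B_{3/4}}$ with zero Calabi invariant. It is completely metrizable in the $C^\infty$ topology. By Banyaga's theorem [Ba], the kernel of $\operatorname{Cal}$ in $\mathcal G(B_1)$ is the commutator subgroup.

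By Baire's theorem, for some $l$ the products of $l$ commutators in $\mathcal G(B_1)$ are dense in a nonempty open subset of $\mathcal K$. Hence products of $2l$ commutators are dense in a fixed neighbourhood $\mathcal N$ of the identity in $\mathcal K$.

Let $S'$ be the mollification of $S$ at scale $n^{-2}$. Then $\|S'-S\|_{C^1}\le C\epsilon n^{-2}$, and therefore $|\operatorname{Cal}\langle S'\rangle|\le C\epsilon n^{-2}$. Compose $\langle S'\rangle$ with the flow of a fixed bump function for time $O(\epsilon n^{-2})$ to obtain $\alpha\in\mathcal K$. For $\epsilon$ small in terms of $n$ we have $\alpha\in\mathcal N$.

Approximate $\alpha$ by a product $\alpha'$ of $2l$ commutators. Then $\phi_2=\alpha'^{-1}\phi_1\in\mathcal G(B_1)$ satisfies
$$|\phi_2|\le C\epsilon,\qquad\|\phi_2-\mathrm{id}\|_\infty\le C\epsilon n^{-2}.$$

*Random translations.* Apply Lemma 3.1 to $\phi_2$, and put $\psi_i=g_ig_{i-1}^{-1}$. Then $\phi_2=e\,\psi_n\cdots\psi_1$ with $|e|\le C\epsilon$ and $|e|_2\le C\epsilon^2$. Poincaré's inequality gives
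$$\|\psi_i-\mathrm{id}\|_2=\|g_i-g_{i-1}\|_2\le C\epsilon n^{-2}.$$

Let $v_1,\dots,v_n$ be independent random vectors with density $\kappa$. Put $\tilde\psi_i(z)=\psi_i(z-v_i)+v_i$ and $\Psi_i=\tilde\psi_i\cdots\tilde\psi_1$. For fixed $z$,
$$D\Psi_n(z)=I+\sum_iZ_i+O(\epsilon^2),\qquad Z_i=(D\psi_i-I)(\Psi_{i-1}(z)-v_i).$$
We have $|Z_i|\le C\epsilon/n$. The conditional mean of $Z_i$ given $v_1,\dots,v_{i-1}$ is a value of $(\psi_i-\mathrm{id})*D\kappa$, so it is $O(\epsilon n^{-2})$. After these means are subtracted, the $Z_i$ are orthogonal. Hence the expectation of $|D\Psi_n(z)-I|^2$ is at most $C\epsilon^2/n$.

Integrate over $B_3$ and choose the $v_i$ accordingly. We obtain $\phi_2\sim_ne\Psi_n=\langle\hat S\rangle\in\mathcal G(B_3)$, with
$$\|D^2\hat S\|_\infty\le C_1\epsilon,\qquad\|D^2\hat S\|_2\le C_1\epsilon/\sqrt n,$$
where $C_1$ is absolute.

*Choice of constants.* Take $K=\lceil C_1C_*\rceil$ and the corresponding $\beta$ from Lemma 3.2. Choose $n\ge(K/\beta)^2$, and then $\epsilon=\epsilon_0$ small enough. Lemma 3.2 with $\delta=\epsilon_0/C_*$ finishes the proof. ∎

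*Proof of Theorem C.* Conjugation by dilations preserves $|\cdot|$, so assume $D(a)=B_{100}$. Iterating Proposition 3.3 gives $\phi=c_1\cdots c_l\psi_l$. Here $c_i$ is a product of $N_0$ commutators in $\mathcal G(B_{101\cdot25^{1-i}})$, and $\psi_l\in\mathcal G(B_{100\cdot25^{-l}})$ has $|\psi_l|\le\epsilon_0$.

The generating function of $\psi_l$ tends uniformly to zero. Hence so does a Hamiltonian generating $\psi_l$.

By Lemma 2.2 with $m=1$, the product $c_2\cdots c_l$ differs by two commutators from a product of disjoint copies of the $c_i$. Disjointly supported maps commute, so the latter is a product of $N_0$ commutators. Take $N_1=2N_0+2$. ∎

## 4. From commutators to packings

**Lemma 4.1.** *For $\tau=(\tau_1,\dots,\tau_n)$ in an open box, suppose that $Y(\tau)\sqcup\bigsqcup_iP_i(\tau_i)$ fills $X$ and that every piece is stable. Suppose that $Y(\tau)$ decreases under inclusion in each variable, and that $P_i(\tau_i)$ increases, with continuous and strictly increasing volume. Then $X$ is stable.*

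*Proof.* By Baire's theorem there is $k_0$ such that, for a dense set of $\tau$ in some smaller box, all pieces have $p_k=1$ for all $k\ge k_0$. The same then holds for every $\tau$ in that box: approximate $\tau$ from above for $Y$, and from below for the $P_i$.

For large $k$, choose $\tau$ near the centre of this box so that each $\operatorname{vol}P_i(\tau_i)$ is an integer multiple of $v=\operatorname{vol}X/k$. Then $\operatorname{vol}Y(\tau)$ is one too, and all these integers exceed $k_0$. Fill each piece with balls of volume $v$. ∎

Use coordinates $(s,t,z)$ with the form $ds\wedge dt+\omega$. The map
$$\Theta_H(s,t,z)=\big(s+H(t,\varphi_H^tz),\,t,\,\varphi_H^tz\big)$$
is symplectic. It takes $\{s=0\}$ to the graph of $H$, and the $t$-lines there to characteristics. For positive functions $H$ on $[0,1]\times D(A)$ and $f$ on $D(A)$, put
$$\mathcal C(H)=\{0<t<1,\ 0<s<H(t,z)\},\qquad T(f)=\{(z,w):\pi|w|^2<f(z)\}.$$

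Polar coordinates embed $\mathcal C(f)$ in $T(f)$. Conversely, $T(f)\preceq\mathcal C(f)$. Indeed, for any $\eta>0$, any disc embeds symplectically in $(0,\infty)\times(0,1)$ with $s\le\pi|w|^2+\eta$ [S, Lemma 3.1.5].

**Lemma 4.2** (cf. [E1]). *Let $H^\lambda>0$ be a smooth family, equal to a fixed radial function outside a compact subset of $D(A)$. If $\varphi^1_{H^\lambda}$ is independent of $\lambda$, then all the $\mathcal C(H^\lambda)$ are symplectomorphic.*

*Proof.* The isotopy $\lambda\mapsto\Theta_{H^\lambda}$ preserves $t$. So it is generated by a function $F_\lambda(t,z)$ independent of $s$ and compactly supported in $z$. This function vanishes at $t=0,1$, because $\varphi^t_{H^\lambda}$ is independent of $\lambda$ there.

Multiply $F_\lambda$ by a function of $s$ that vanishes near $\{s\le0\}$ and equals $1$ near the graphs over $\operatorname{supp}F_\lambda$. The new flow preserves $\{t=0\}$, $\{t=1\}$ and $\{s=0\}$, and it carries graph to graph. ∎

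**Proposition 4.3.** *Let $10a<A$ and $\mu>0$. Let $f_0,\dots,f_{4N}$ be smooth positive radial functions on $D(A)$ that agree outside a compact subset, and put $h=\sum f_i$. Let $K(t,z)$ and $V(z)$ be smooth and compactly supported in $D(a)$. Assume:*

1. *on $D(10a)$, all $f_i$ take values in $[9\mu,10\mu]$, and each $f_i$ with $i\ge1$ has constant slope $-\frac12$ or $-\frac32$ in $x$;*
2. *$K\ge-\mu$, $|V|\le\mu$ and $\{f_0,V\}=0$;*
3. *$(\varphi_V^1)^{-1}\varphi_K^1$ is an approximate product of $N$ commutators in $D(a)$.*

*Then $T(f_0+V)\sqcup\bigsqcup_{i\ge1}T(f_i)\preceq\mathcal C(h\#K)$.*

*Proof.* Put $m=4N+1$. Given a small $\eta>0$, write $\varphi^1_K=\varphi_V^1\,c\,\varphi^1_{E_0}$, where $c$ is a product of $N$ commutators and $\|E_0\|_\infty<\eta$.

*Half-turns.* For $i\ge1$, the map $\varphi^1_{f_i}$ equals $R=-\mathrm{id}$ on $D(10a)$. Some conjugate $R'$ of $R$ under $\mathcal G(D(10a))$ displaces $D(a)$. For $\alpha,\alpha'\in\mathcal G(D(a))$, the classical identity $[\alpha,\alpha']=[[\alpha,R'],\alpha']$ writes $[\alpha,\alpha']$ as a product of four conjugates of $R$.

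Hence there are $g_i\in\mathcal G(D(10a))$ such that, with $\tilde f_0=f_0+V$ and $\tilde f_i=f_i\circ g_i^{-1}$,
$$\varphi^1_{\tilde f_0}\varphi^1_{\tilde f_1}\cdots\varphi^1_{\tilde f_{4N}}=\varphi_h^1\varphi_V^1c.\tag{4.1}$$

*Concatenation.* Divide $[0,1]$ into equal intervals $I_{4N},\dots,I_0$, in this order. Take a smooth partition of unity $\beta_i(t)$ with $\int\beta_i=1/m$, where $\beta_i$ is the indicator of $I_i$ except very near the division points. Put
$$B=m\sum\beta_if_i,\qquad G=m\sum\beta_i\tilde f_i,\qquad H=B\#K.$$
Radial Hamiltonians commute and $\int B\,dt=h$. So Lemma 4.2, applied to $((1-\lambda)h+\lambda B)\#K$, gives $\mathcal C(h\#K)\cong\mathcal C(H)$.

As the transition intervals shrink, $\varphi_G^1$ converges in $C^\infty$ to (4.1), and it agrees with (4.1) outside a fixed compact subset of $D(10a)$. We may therefore assume that $\varphi_H^1=\varphi^1_{G'}$ for $G'=G\#E$, with $E$ compactly supported in $D(10a)$ and $\|E\|_\infty<2\eta$.

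*Contracting a loop.* The loop $\ell_t=\varphi^t_H(\varphi^t_{G'})^{-1}$ is generated by $L=H-G'\circ\ell_t^{-1}$, which is compactly supported in $D(10a)$. On that disc, hypotheses 1 and 2 give $L\ge-4m\mu$ and $G'\ge7m\mu$.

For $0<\lambda\le1$, the function $L^\lambda(t,z)=\lambda^2L(t,z/\lambda)$ also generates a loop. The Hamiltonians $H^\lambda=L^\lambda\#G'$ are therefore positive and have the same time-one map. Moreover $H^1=H$, and $H^\lambda\to G'$ uniformly as $\lambda\to0$. By Lemma 4.2, the set $\{0<t<1,\ 0<s<G-3\eta\}$ embeds in $\mathcal C(h\#K)$.

Away from the division points, the part of this set over $I_i$ is $\{0<s<m\tilde f_i-3\eta\}$. For $i\ge1$, the map $\mathrm{id}\times g_i^{-1}$ identifies it with $\{0<s<mf_i-3\eta\}$. Rescale each $I_i$ to unit length. As $\eta$ and the transition intervals shrink, these sets exhaust $\mathcal C(f_0+V)$ and the $\mathcal C(f_i)$. ∎

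The pieces that we remove from a domain in §6 have cusps, so we need the following case of stability.

**Lemma 4.4.** *Let $g>0$ be smooth on $[0,A)$, with $g'<0$ and $g(x)=c\,e^{-1/(A-x)}$ near $A$. Then $T(g)$ is stable.*

*Proof.* Constants here may depend on $g$. Exchanging $z$ and $w$ identifies $T(g)$ with $T(h_*)$, where $h_*=g^{-1}$. This function is smooth with negative derivative on $(0,g(0)]$, and $h_*(x)=A-1/\log(c/x)$ near $0$.

Put $N=N_1+2$ and $m=4N+1$. Choose $x_1>0$ and a smooth function $f$ such that:

- $f$ has slope $-\frac12$ on an interval $[0,10a]$ with $10a<x_1$;
- $f=h_*/m$ for $x\ge x_1$;
- on $[0,x_1]$, both $mf$ and $h_*$ are within $A/(100m)$ of $A$.

Take a dyadic partition of unity $\zeta(2^jx)$ with $\operatorname{supp}\zeta\subset(\frac12,2)$. For $j\ge J$, with $J$ large, put
$$v_j(x)=-\int_x^\infty\zeta(2^jy)h_*'(y)\,dy\ge0,\qquad h=h_*-\sum_{j\ge J}v_j.$$
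Then $h$ is smooth and $0\le h_*-h\le C/J$. As a function of $z$, $v_j$ is supported in $D(2^{1-j})$ and has Hessian at most $C2^j/j^2$. So there are integers $n_j$ with
$$|\varphi_{v_j}^{1/n_j}|\le\epsilon_0/3,\qquad\sum_{j\ge J}n_j2^{1-j}\le C/J.$$

Let $K_\nu=\sum_{j=J}^\nu v_j$. Apply Lemma 2.2 to the factorization $\varphi^1_{K_\nu}=\prod_j(\varphi_{v_j}^{1/n_j})^{n_j}$, using disjoint translates. This gives $\varphi^1_{K_\nu}\sim_2\psi_\nu$ in $D(a/2)$, with $|\psi_\nu|\le\epsilon_0/3$.

Fix a radial $u\in C_c^\infty(D(a/2))$ with integral $1$. Put $\gamma_\nu=\int K_\nu$ and $\gamma=\lim\gamma_\nu$. For $J$ large, Theorem C applies to $(\varphi^1_{\gamma_\nu u})^{-1}\psi_\nu$ for all $\nu$. This verifies hypothesis 3 of Proposition 4.3 for $K_\nu$ and $V=\gamma_\nu u$.

Fix a nonzero bump function $\xi\ge0$ supported in $(10a,x_1)$. For small parameters $\tau_i$ put
$$f_i=f+\tau_i\xi\quad(1\le i\le4N),\qquad f_0=h-\sum_{i\ge1}f_i.$$
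The remaining hypotheses hold with $\mu=2A/(19m)$. Since $h\#K_\nu=h+K_\nu\le h_*$, letting $\nu\to\infty$ shows that
$$T(f_0+\gamma u)\sqcup\bigsqcup_{i\ge1}T(f_i)\preceq T(h_*).$$
Both sides have volume $\int h+\gamma$. The pieces have smooth boundary, so (K2) and Lemma 4.1 apply. ∎

## 5. Proof of Theorem A

A ball of capacity $c$ satisfies $c\sqrt{2k}-\frac32c\le c_k\le c\sqrt{2k}$. Also $c_k(\bigsqcup U_i)=\max\sum c_{k_i}(U_i)$, taken over $\sum k_i\le k$ [H1]. Choose the $k_i$ proportional to the volumes, rounded down. By monotonicity we obtain:
$$\text{if finitely many balls fill }U,\text{ then }\inf_ke_k(U)>-\infty.\tag{5.1}$$

**The domain.** Let $q$ be a smooth function supported in a small interval $[0,x_1)$, with $0\le q'\le1$ and with $q'=1$ on $[0,10a]$ for some $a>0$. On $D(1)$ put
$$f_0=1-x+q,\qquad f_1=f_2=f_3=1-x+\tfrac12q,\qquad f_4=\dots=f_8=1-x-\tfrac12q.$$
Their sum is $h=9(1-x)$, and $f_0$ is constant on $D(10a)$. Hypothesis 1 of Proposition 4.3 holds with $N=2$ and $\mu=2/19$.

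Choose decreasing radii $r_j\le4^{-j}$ with $\sigma(r_j)\ge16^jr_j$. Let $b\ge0$ be smooth, convex and nonincreasing on $[0,\infty)$, supported in $[0,1)$, with $b(0)=1$. Put
$$A_j=\pi r_j^2,\qquad n_j=\lceil2^{-j}/A_j\rceil,\qquad v_j(x)=2^jA_j\,b(x/A_j).$$

Since $n_jA_j\le2^{1-j}$, we can place $n_j$ disjoint discs of radius $r_j$ in a square of side $C2^{-j/2}$. For $j\ge J$, with $J$ large, arrange these squares disjointly in $D(a)$ so that they converge to the origin. Let $V_j$ be the sum of the corresponding $n_j$ translates of $v_j$.

Let $\beta_j\ge0$ be functions on $\mathbb R/\mathbb Z$, supported in $|t|<2^{-j}$, with integral $1$ and $|\beta_j^{(l)}|\le C2^{(l+1)j}$ for $l\le2$. With $s=\pi|w|^2$ and $t=\arg w/2\pi$, define
$$X=\Big\{z\in D(1),\ \ s<f_0(z)+\sum_{j\ge J}\beta_j(t)V_j(z)\Big\}.$$

**Regularity.** The function $\beta_jV_j$ has first derivatives $O(4^jr_j)$ and second derivatives $O(4^j)$. Over a distance $d$, its gradient therefore changes by at most
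$$C4^j\min(d,r_j)\le C4^{-j}\sigma(d).$$
Hence $X$ is of class $C^{1,\sigma}$, and its boundary is smooth except over $(t,z)=(0,0)$. For $x_1$ small and $J$ large it is $C^1$-close to the ball, and so it is star-shaped.

**The obstruction.** Let $X^\nu$ be defined like $X$, with the sum restricted to $j\le\nu$. Put $V^\nu=\sum_{j=J}^\nu V_j$.

We have $X^\nu\cong T(f_0+V^\nu)$. To see this, take periodic functions $b_j$ with $b_j'=\beta_j-1$, and use the flow of $\sum_{j=J}^\nu b_j(t)V_j(z)$, cut off near $s=0$. Near the boundary, its time-one map preserves $t$, $f_0$ and every $V_j$, and it adds $\sum(\beta_j-1)V_j$ to $s$.

Let $K_\nu=\sum_{j=J}^\nu n_jv_j\ge0$. Lemma 2.2 gives $\varphi^1_{K_\nu}\sim_2\varphi^1_{V^\nu}$ in $D(a)$. Apply Proposition 4.3, which requires no upper bound on $K_\nu$, and let $\nu\to\infty$. We find that
$$X\sqcup\bigsqcup_{i=1}^8T(f_i)\quad\text{fills}\quad T(h_\infty),\qquad h_\infty=9(1-x)+\sum_{j\ge J}n_jv_j.$$

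The function $h_\infty$ is convex and strictly decreasing on $(0,1]$. It is integrable because $\int n_jv_j\le2A_j$. It tends to $\infty$ at $0$ because $n_jv_j(0)\ge1$. After exchanging $z$ and $w$, the set $T(h_\infty)$ is therefore the domain $X_g$ of (K1), with $g=h_\infty^{-1}$.

By (K2), each $T(f_i)$ is filled by finitely many balls. If $X$ were too, then so would be $X_g$. This contradicts (K1) and (5.1). ∎

## 6. Proof of Theorem B

Let $X=\{\rho<0\}\subset M$. Choose smooth functions $\rho_\nu>\rho$ that converge to $\rho$ in $C^1$ and are bounded in $C^2$. Put $X_\nu=\{\rho_\nu<0\}\subset X$. For large $\nu$ these are smooth connected domains, and $\operatorname{vol}X_\nu\to\operatorname{vol}X$.

We first show that, up to symplectomorphism, all these domains differ from one of them only inside fixed disjoint boxes.

**Step 1: charts.** Fix a compatible metric. At each $p\in\partial X$ take a Darboux chart $(s,t,z)$, with uniform bounds in $p$, that is unitary at $p$ and has $\partial_s$ as the outward normal there. Magnify all lengths by $1/r$. This rescales $\omega$, which does not affect stability.

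Given $R$ and $\epsilon$, the following hold for $r$ small and then $\nu_0$ large.

- (a) Each chart is defined on the ball of radius $R$ and is $(1+\epsilon)$-bi-Lipschitz.
- (b) For centres at distance at most $R/10$, the transition map is $\epsilon$-close in $C^2$ to a map $(s,t,z)\mapsto(s,t+t_0,e^{i\vartheta}z+z_0)$.
- (c) In each chart and for all $\nu\ge\nu_0$, we have $X_\nu=\{s<F(t,z)\}$ with $\|F\|_{C^2}\le\epsilon$.

Property (c) is where the $C^{1,1}$ hypothesis is essential.

Let $p_1,\dots,p_n$ be a maximal $1$-separated subset of $\partial X$. In the $j$-th chart consider the box
$$Z_j=\{|s|\le L,\ |t-t_j|\le\delta,\ |z|\le30\},\qquad t_j\in[4,5].$$
Take $R=100(L+40)$. By (a) and (b), $Z_i$ can meet $Z_j$ only if $d(p_i,p_j)\le70$. For each $j$ there are at most $m_1$ such indices $i$, with $m_1$ absolute. When $\epsilon\ll\delta$, each of them excludes an interval of length at most $5\delta$ for $t_j$. So with $\delta=1/(10m_1)$ we can choose the $t_j$ inductively to make the boxes disjoint.

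Put $a=50\pi$ and $m=4N_1+1$, and fix $L$ with $(L-1)\delta>100ma$. Now $\delta$, $L$ and $R$ are absolute constants. We take $\epsilon$ sufficiently small in terms of them.

**Step 2: moving the discrepancy into the boxes.** Take a partition of unity $\zeta_j$ near $\partial X$, with $\zeta_j$ supported in the ball of radius $2$ in the $j$-th chart and $\|\zeta_j\|_{C^2}\le C$. Fix $\nu\ge\nu_0$ and put
$$X^{(j)}=\{\rho_{\nu_0}+(\zeta_1+\dots+\zeta_j)(\rho_\nu-\rho_{\nu_0})<0\}.$$
Then $X^{(0)}=X_{\nu_0}$ and $X^{(n)}=X_\nu$. In each chart, $\rho_\nu$ and $\rho_{\nu_0}$ are $C^2$-close to $s$ after division by a common constant. So every $X^{(j)}$ satisfies (c), with $C\epsilon$ in place of $\epsilon$.

In the $j$-th chart, let $F$ and $F'$ be the graph functions of $X^{(j-1)}$ and $X^{(j)}$. They agree outside $\{|t|,|z|\le2\}$. Cut both off in the same way outside $\{|t|,|z|\le40\}$, and start their flows at $t=-3$.

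The map $\Theta_{F'}\Theta_F^{-1}$ takes the first graph to the second. It is $C\epsilon$-close to the identity in $C^1$, and it is the identity on the connected set $\{t\le-2\}\cup\{|z|\ge3\}$. So it equals $\langle S\rangle$, where $S$ vanishes on that set and $\|S\|_{C^2}\le C\epsilon$.

Let $\chi(s,t)$ equal $1$ for $|s|\le1$, $t\le t_j-\delta/8$, and vanish for $|s|\ge2$ or $t\ge t_j+\delta/8$. Then $\Psi_j=\langle\chi S\rangle$ is a compactly supported symplectomorphism of $M$, $C\epsilon$-close to the identity in $C^1$. Put
$$U_j(\theta)=\{|s|\le1,\ |t-t_j|\le\theta\delta,\ |z|\le3+\theta\}\subset Z_j.$$
By construction, $\Psi_j$ maps $\partial X^{(j-1)}\setminus U_j(1/7)$ into $\partial X^{(j)}$.

Let $\Psi=\Psi_n\cdots\Psi_1$. Every unit ball meets boundedly many of the supports. So $\Psi$ and all the partial products are $C\epsilon$-close to the identity in $C^1$, with $C$ independent of $n$ and $\nu$. It follows that $\Psi$ maps $\partial X_{\nu_0}\setminus\bigcup U_j(1/6)$ into $\partial X_\nu$.

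The domain $X_\nu'=\Psi^{-1}(X_\nu)$ is the subgraph of a $C^1$-small function in every chart. Therefore it agrees with $X_{\nu_0}$ outside $\bigcup U_j(1/5)$.

**Step 3: the holonomy in a box.** In the $j$-th chart, let $F_{\nu_0}$ and $F_\nu$ be the graph functions of $X_{\nu_0}$ and $X_\nu$. Use $\Theta_{F_{\nu_0}}$ to change coordinates so that $X_{\nu_0}=\{s<0\}$. Then rescale $t$ and $s$ symplectically so that $[t_j-\delta/2,t_j+\delta/2]$ becomes $[0,1]$.

These coordinates do not depend on $\nu$. In them, $Z_j$ contains a neighbourhood of $\{|s|\le100ma\}\times[0,1]\times\overline{D(11a)}$, and there
$$X'_\nu=\{s<K_{j,\nu}(t,z)\},\qquad\operatorname{supp}K_{j,\nu}\subset(\tfrac14,\tfrac34)\times D(a/2).$$
We claim that
$$\|K_{j,\nu}\|_\infty\le C\epsilon,\qquad|\varphi^1_{K_{j,\nu}}|\le C\epsilon.\tag{6.1}$$

The first bound is clear. For the second, consider the restriction of $\Theta_{F_{\nu_0}}^{-1}\Psi^{-1}\Theta_{F_\nu}$ to $\{s=0\}$. It parametrizes $\partial X'_\nu$, sends $t$-lines to characteristics, and is $C\epsilon$-close to the inclusion in $C^1$. By the implicit function theorem, the characteristic holonomy between two $t$-levels is $C\epsilon$-close to the identity in $C^1$. The holonomy across the box is $\varphi^1_{K_{j,\nu}}$, which proves (6.1).

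Put $\gamma_{j,\nu}=\iint K_{j,\nu}=O(\epsilon)$. Pass to a subsequence so that $\gamma_{j,\nu}\to\gamma_j$ for every $j$. Since $\Psi$ preserves volume,
$$\operatorname{vol}X=\operatorname{vol}X_{\nu_0}+\sum_j\gamma_j.\tag{6.2}$$

Fix a radial $u\in C_c^\infty(D(a/2))$ with integral $1$. By (6.1) and Theorem C, $(\varphi^1_{\gamma_{j,\nu}u})^{-1}\varphi^1_{K_{j,\nu}}$ is an approximate product of $N_1$ commutators in $D(a)$.

**Step 4: cutting.** Fix a smooth $f>0$ on $[0,11a)$ with $f'<0$, such that $f=50a-x/2$ on $[0,10a]$ and $f=e^{-1/(11a-x)}$ near $11a$. Extended by zero, it is smooth. Fix a nonzero bump function $\xi\ge0$ supported in $(10a,11a)$. For small parameters $\tau_{j,i}$, with $0\le i\le4N_1$, put
$$f_{j,i}=f+\tau_{j,i}\xi,\qquad h_j=\sum_if_{j,i}.$$
Let $\beta:\mathbb R\to[0,2]$ be smooth, positive exactly on $(0,1)$, at least $\frac12$ on $[\frac14,\frac34]$, and of integral $1$.

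Define $Y(\tau)$ from $X_{\nu_0}$ by replacing $\{s<0\}$ with $\{s<-\beta(t)h_j(z)\}$ in the $j$-th box. This is a smooth connected domain that does not depend on $\nu$. The domain $X'_\nu$ contains the disjoint union of $Y(\tau)$ and the sets
$$W_{j,\nu}=\{0<t<1,\ z\in D(11a),\ -\beta h_j<s<K_{j,\nu}\}.$$

Apply $\Theta_{\beta h_j}$ to $W_{j,\nu}$, and then the symplectic substitution $(s,t)\mapsto(s/\beta(t),\int_0^t\beta)$. This gives $W_{j,\nu}\cong\mathcal C(h_j\#K')$, where $K'$ is a time reparametrization of $K_{j,\nu}$ and $\|K'\|_\infty\le C\epsilon$.

Proposition 4.3 applies with $\mu=5a$ and $V=\gamma_{j,\nu}u$. Letting $\nu\to\infty$, we conclude that
$$Y(\tau)\ \sqcup\ \bigsqcup_j\Big(T(f_{j,0}+\gamma_ju)\sqcup\bigsqcup_{i\ge1}T(f_{j,i})\Big)\preceq X.$$
By (6.2), the volumes agree.

The domain $Y(\tau)$ is stable by (K2). For small $\epsilon$ and $\tau$, the profiles of all the other pieces have negative derivative, so these pieces are stable by Lemma 4.4. Each of them increases with its own parameter, while $Y(\tau)$ decreases. By Lemma 4.1, $X$ is stable. ∎

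**Proof of the Corollary.** By Theorem B, every $C^{1,1}$ domain is filled by finitely many balls. Part (a) follows from (K1), (5.1) and Theorem A.

The lower bound in (b) is (5.1). For the upper bound we use Hutchings' complement argument [H1, H2]. Take a ball $\mathbf B\supset\overline X$ and put $X^*=\mathbf B\setminus\overline X$. This is a finite union of $C^{1,1}$ domains, so $e_l(X^*)$ is bounded below. With $l=\lfloor k\operatorname{vol}X^*/\operatorname{vol}X\rfloor$,
$$c_k(X)\le c_{k+l}(\mathbf B)-c_l(X^*)\le2\sqrt{k\operatorname{vol}X}+O(1).\qquad∎$$

## References

- [Ba] A. Banyaga, *Sur la structure du groupe des difféomorphismes qui préservent une forme symplectique*, Comment. Math. Helv. 53 (1978).
- [Bi] P. Biran, *A stability property of symplectic packing*, Invent. Math. 136 (1999).
- [Bo] M. E. Bogovskii, *Solution of the first boundary value problem for an equation of continuity of an incompressible medium*, Dokl. Akad. Nauk SSSR 248 (1979).
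- [BH] B. Bojarski, P. Hajłasz, *Pointwise inequalities for Sobolev functions and some applications*, Studia Math. 106 (1993).
- [BHO] O. Buse, R. Hind, E. Opshtein, *Packing stability for symplectic 4-manifolds*, Trans. Amer. Math. Soc. 368 (2016).
- [BIP] D. Burago, S. Ivanov, L. Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008).
- [CH] D. Cristofaro-Gardiner, R. Hind, *Boundaries of open symplectic manifolds and the failure of packing stability*, arXiv:2307.01140.
- [E1] O. Edtmair, *Packing stability and the subleading asymptotics of symplectic Weyl laws*, arXiv:2509.15390.
- [E2] O. Edtmair, *Smooth perfectness of Hamiltonian diffeomorphism groups*, arXiv:2509.16327.
- [H1] M. Hutchings, *Quantitative embedded contact homology*, J. Differential Geom. 88 (2011).
- [H2] M. Hutchings, *ECH capacities and the Ruelle invariant*, J. Fixed Point Theory Appl. 24 (2022).
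- [JSW] R. Jones, A. Seeger, J. Wright, *Strong variational and jump inequalities in harmonic analysis*, Trans. Amer. Math. Soc. 360 (2008).
- [L] F.-C. Liu, *A Luzin type property of Sobolev functions*, Indiana Univ. Math. J. 26 (1977).
- [M] J. Mather, *Commutators of diffeomorphisms*, Comment. Math. Helv. 49 (1974).
- [S] F. Schlenk, *Embedding Problems in Symplectic Geometry*, de Gruyter, 2005.
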